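# TURBULENT DIFFUSION IN THE NAVIER–STOKES AND EULER FLOWS THAT PRESERVE THE ENSTROPHY MEASURE

Claude

*Autonomous unpublished manuscript*

A passive scalar is advected by a two-dimensional Navier–Stokes flow with space-time white noise, or by an unforced Euler flow, distributed according to the enstrophy measure. Its effective diffusivity and its decay rate are shown to exceed the molecular values by a power of the Reynolds number. For the Euler flow, uniqueness is shown to fail in every $L^p$, $p<\infty$, for the transport equation and for the Liouville equation of the fluid with one marked particle.

**1. Introduction.** This paper deals with the flow
$$d\omega+u\cdot\nabla\omega\,dt=\nu\Delta\omega\,dt+\sqrt{2\nu}\,(-\Delta)^{1/2}dW,\qquad u=\nabla^\perp\Delta^{-1}\omega,\tag{1.1}$$
on the two-dimensional torus, where $W$ is a cylindrical Wiener process. For every $\nu\ge0$ the enstrophy measure $\mu$, under which $\omega$ is a spatial white noise, is invariant. Albeverio and Cruzeiro [1] constructed stationary solutions, both for $\nu>0$ and for the Euler equation $\nu=0$ (see also [12]). For $\nu>0$, Da Prato and Debussche [9] found strong solutions, Albeverio and Ferrario [2] proved pathwise uniqueness among the solutions which preserve $\mu$, and Hairer and Rosati [13] gave a global theory which does not use $\mu$.

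These well-posedness results treat the nonlinearity as a perturbation at small scales, with $\nu$ fixed. The Reynolds number of (1.1) is $1/\nu$, and the wave numbers between $1$ and $1/\nu$ form an inertial range with no small parameter. Little is known about the dynamics in that range. To our knowledge it has not been shown that these flows have the most familiar property of turbulence, namely that they spread a dye much faster than molecular diffusion does.

We prove that they do. Let $\theta$ solve
$$\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,\tag{1.2}$$
and suppose for the moment that $0\le\nu\le\kappa\le1$. There is an absolute constant $\eta>0$ for which the following statements hold.

* The effective diffusivity at time $t\le1$ is at least $c\kappa(t/\kappa)^\eta$. Thus the mean square separation of two particles grows at least like $t^{1+\eta}$ throughout the inertial range (Theorem 4.1).
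* For $t\ge1$, with probability at least $1-C\kappa^\eta$, all solutions of mean zero satisfy $\|\theta(t)\|_2\le\exp(-\kappa^{1-\eta}t)\|\theta(0)\|_2$ (Theorem 4.2).

Both results apply to every Albeverio–Cruzeiro solution of the Euler equation. No Markov property, mixing or uniqueness is assumed. The Euler dynamics is nevertheless essential, since the decay estimate is false for a time-independent field with law $\mu$ (Remark 2.2).

The same construction bears on the uniqueness problem for the Liouville operator of the Euler flow, which goes back to [3]. We show that uniqueness fails in every $L^p$, $p<\infty$, once the position of one fluid particle is added to the state (Theorem 4.3).

Much stronger decay is known in other settings. For the Navier–Stokes equation with smooth noise, Bedrossian, Blumenthal and Punshon-Smith [7] obtained the dissipation time $|\log\kappa|$, but with the viscosity fixed. Anomalous dissipation holds for specially constructed velocity fields [5], Euler solutions [8] and random forces [14]. Richardson dispersion holds in a kinematic model in which small eddies are carried by large ones [11, 16], whereas it is excluded for classes of time-independent fields [6]. Power-law superdiffusion is proved in [4] for time-independent fields in a perturbative regime. In the present paper the velocity is neither prescribed nor constructed for the purpose, the regime is not perturbative, and the estimates are uniform as $\nu\to0$.

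Two problems remain open. Our exponent $\eta$ is small, while dimensional analysis predicts $\eta=1$, that is, anomalous dissipation. Also, we do not decide uniqueness for the Euler equation without the marked particle.

The proof combines several known ideas. Lower bounds on a diffusivity by trial fluxes are classical [10]. Trial functions in a Wiener chaos are used in [17, 21] to exploit a logarithmic divergence. The repeated transfer of a defect to higher frequencies is as in convex integration for the transport equation [20], and the importance of sweeping by the large scales appears in [5, 11, 16]. The new ingredient is a family of spaces of polynomials on which the material derivative of the Euler flow has the size of an inverse turnover time, whatever the degree. This allows a logarithmic gain to be iterated into a power.

Section 2 introduces the equations. The trial fluxes are built in Section 3, and the three theorems are proved in Section 4. The Appendix contains two Gaussian estimates.

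**2. The Navier–Stokes equation and the passive scalar.** The torus $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$ carries the normalized Lebesgue measure. We write $\|\cdot\|_p$ for its $L^p$ norms, $\langle\cdot,\cdot\rangle$ for the bilinear pairing, and $|x|$ for the distance from $x$ to $0$. We set $v^\perp=(-v_2,v_1)$, $\psi=\Delta^{-1}\omega$ and $u=\nabla^\perp\psi$.

The letters $J,K,M,N$ denote elements of $\{1,2,4,\dots\}$. Let $\chi$ be smooth, radial and nonincreasing, equal to $1$ on $|k|\le1$ and to $0$ on $|k|\ge2$. For $f$ of mean zero, $f_{\le N}$ and $f_N$ are given by the Fourier multipliers $\chi(k/N)$ and $\chi_N(k)=\chi(k/N)-\chi(2k/N)$, and $f_{>N}=f-f_{\le N}$. Constants implied by $\lesssim$ are absolute unless stated otherwise.

The enstrophy measure $\mu$ is the centered Gaussian measure on distributions of mean zero for which $\mathbb E_\mu\langle\omega,g\rangle^2=\|g\|_2^2$ when $g$ is real and of mean zero. The norm of $L^2(\mu)$ is written $\|\cdot\|$. Under $\mu$, the function $\psi$ is continuous, $\|\psi\|_\infty$ has all moments, and $u\in L^2(\mu;H^{-s})$ for every $s>0$.

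For a trigonometric polynomial $g$, the limit
$$B_g=\lim_{N\to\infty}\langle\omega_{\le N},u_{\le N}\cdot\nabla g\rangle$$
exists in every $L^p(\mu)$, $p<\infty$, and is centered [1, 2]. A *polynomial* will mean a polynomial in finitely many Fourier coefficients $\hat\omega(k)$. The Liouville operator $L$ is the derivation determined by $L\langle\omega,g\rangle=B_g$. It commutes with translations and is antisymmetric in $L^2(\mu)$ [1, 3]. We denote by $S$ the operator which multiplies the Wick product $:\!\hat\omega(k_1)\cdots\hat\omega(k_n)\!:$ by $\sum_j|k_j|^2$.

DEFINITION 2.1. Let $0\le\nu\le1$. A *white noise solution* of (1.1) is a process $\omega$, adapted to a filtration for which $W$ is a Wiener process, such that:

(i) $\omega_t$ has law $\mu$ for every $t\ge0$;

(ii) $\psi$ is continuous on $[0,\infty)\times\mathbb T^2$;

(iii) for every trigonometric polynomial $g$,
$$d\langle\omega_t,g\rangle=[B_g(\omega_t)+\nu\langle\omega_t,\Delta g\rangle]\,dt+\sqrt{2\nu}\,\langle dW_t,(-\Delta)^{1/2}g\rangle .$$

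REMARK 2.1. Condition (ii) is only a choice of version. By (i) and (iii), the increments of $\psi_K(t,x)$ for $|t-s|\le1$ are bounded in every $L^p(\mathbb P)$ both by $C/K$ and by $CK^C(|t-s|^{1/2}+|x-y|)$. We may therefore sum over $K$ and apply Kolmogorov's criterion. Hence the solutions of [1, 2, 9, 12] are included. For $\nu>0$, (1.1) is the equation of [2] after a rescaling of time and velocity.

If $F$ is a polynomial, Itô's formula gives
$$dF(\omega_t)=(LF-\nu SF)(\omega_t)\,dt+dZ_t,\qquad \mathbb E|Z_t-Z_s|^2=2\nu|t-s|\,\|S^{1/2}F\|^2,\tag{2.1}$$
where $Z$ is a continuous martingale.

Let $0<\kappa\le1$. Since $u$ is a distribution, we read (1.2) as
$$\frac d{dt}\langle\theta,f\rangle=\langle\nabla\theta,\ \psi\nabla^\perp f-\kappa\nabla f\rangle,\qquad f\in H^1.\tag{2.2}$$
The part of this form containing $\psi$ is bounded and antisymmetric. By Lions' theorem [18], each $\theta(0)\in L^2$ gives a unique solution in $C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)$, and
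$$\|\theta(s)\|_2^2=\|\theta(t)\|_2^2+2\kappa\int_s^t\|\nabla\theta\|_2^2\,dr .\tag{2.3}$$
We denote by $U(t)$ the map $\theta(0)\mapsto\theta(t)$ on the functions of mean zero.

We also use the solution $\theta=x_1+\vartheta$, with $\vartheta$ periodic and $\vartheta(0)=0$. It is defined by (2.2) with $\vartheta$ on the left-hand side. It is adapted, and the choice $f=\vartheta$ gives
$$\|\vartheta(t)\|_2^2+\kappa\int_0^t\|\nabla\vartheta\|_2^2\,ds\le\kappa^{-1}\int_0^t\|\psi\|_2^2\,ds.\tag{2.4}$$
The *effective diffusivity* is
$$\kappa_{\rm eff}(t)=\frac\kappa t\,\mathbb E\int_0^t\|e_1+\nabla\vartheta(s)\|_2^2\,ds .$$
Its meaning is the usual one. In a smooth velocity field, trace two particles backward for a time $t$ from the same uniformly distributed point, with independent molecular noises. Then $4t\kappa_{\rm eff}(t)$ is the mean square difference of their first coordinates.

REMARK 2.2. Suppose that $\omega$ has law $\mu$ but does not depend on time. Take $\theta(0)=\psi$ and $f=\psi_{\le K}$ in (2.2), with $K$ comparable to $1/\kappa$. Since $\psi\nabla^\perp f=\nabla^\perp(f^2/2)+\psi_{>K}\nabla^\perp f$, (2.3) gives
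$$|\langle\theta(t)-\psi,f\rangle|\le(t/2\kappa)^{1/2}\|\psi\|_2\big(\|\psi_{>K}\nabla f\|_2+\kappa\|\nabla f\|_2\big).$$
The expectation of the right-hand side is $\lesssim(\kappa t\log(2/\kappa))^{1/2}$. Hence a frozen field shortens the dissipation time by at most a logarithmic factor.

**3. Trial fluxes under the enstrophy measure.** This section involves only $\mu$ and $L$.

Fix $q\in\mathbb Z^2$. With a complex, scalar or vector valued $F\in L^2(\mu)$ we associate the *$q$-field*
$$F(x,\omega)=e^{iq\cdot x}F(\omega(\cdot+x)),$$
which satisfies $\mathbb E_\mu\|F(\cdot,\omega)\|_2^2=\|F\|^2$. We identify a field with its value at $x=0$, so that $\nabla F$ is the gradient of the field at $0$. Quantities such as $\psi$ and $u_K$ are $0$-fields, and the product of a $0$-field and a $q$-field is a $q$-field.

For vector fields we write $V\equiv V'$ if $V-V'$ is divergence free and of spatial mean zero for $\mu$-a.e. $\omega$. For a polynomial vector field $\Psi$ we set
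$$\mathcal T\Psi=L\Psi-\psi\nabla^\perp\operatorname{div}\Psi,\qquad\text{so that}\qquad\operatorname{div}\mathcal T\Psi=(L+u\cdot\nabla)\operatorname{div}\Psi.\tag{3.1}$$
Our aim is to show that a constant vector is equivalent, modulo the range of $\mathcal T$, to a very small field.

A polynomial has *band $M$* if it is a combination of products $\hat\omega(k_1)\cdots\hat\omega(k_n)$ with $\sum|k_j|\le M$. If moreover $|q|\le M$, its $q$-field has spectrum in $|k|\le2M$, and
$$\|\nabla^jF\|\le(2M)^j\|F\|,\qquad\|S^{j/2}F\|\le M^j\|F\|.\tag{3.2}$$

A *bump at $(K,y)$* is a trigonometric polynomial $g$ with spectrum in $K/3\le|k|\le2K$ such that $|g(x)|\le C_jK(1+K|x-y|)^{-j}$ for all $j$. The constants $C_j$ will always be absolute. If $g$ is a bump, so is $K^{-1}\partial_ig$. Moreover, $K^{1-|\alpha|}\partial^\alpha\psi_K(y)=\langle\omega,g\rangle$ for a bump $g$ at $(K,y)$.

The periodized Meyer wavelets [19] form a real orthonormal basis $(g_I)$ of the functions of mean zero. Each $g_I$ is a bump at some $(K_I,y_I)$, and there are three wavelets for each $K$ and each point of the grid of mesh $2\pi/K$. The variables $\xi_I=\langle\omega,g_I\rangle$ are independent standard Gaussians. Let $a_I=\partial/\partial\xi_I$ and $a_I^*=\xi_I-a_I$, and define
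$$\beta=\tfrac1{40},\qquad\rho_I=1+K_I|y_I|,\qquad h_I=K_I^\beta\rho_I^{1/4},\qquad\mathcal N=\sum_Ih_Ia_I^*a_I .$$
Let $\mathcal V_M$ be the spectral subspace $\{\mathcal N\le M^\beta\}$. It is spanned by the finitely many products $:\!\xi_{I_1}\cdots\xi_{I_n}\!:$ with $\sum h_{I_j}\le M^\beta$, and it is stable under each $a_I$. Its elements have band $2M$, because $\sum K_{I_j}^\beta\le M^\beta$ implies $\sum K_{I_j}\le M$. We use the same symbol for vector valued functions.

The *degree* of a random variable is the highest order of Wiener chaos that it contains. If $Q=\sum_d\sum c_{I_1\dots I_d}:\!\xi_{I_1}\cdots\xi_{I_d}\!:$ has degree at most four, with $c$ symmetric, we put
$$[Q]_N^2=\sum_d\sum|c_{I_1\dots I_d}|^2\prod_{j=1}^d(m^N_{I_j})^2,\qquad m^N_I=\frac{h_I}{N^\beta}+\Big(\frac{N^\beta}{h_I}\Big)^{1/2}.$$
The norm $\{Q\}_N$ is defined in the same way with the smaller weights $\bar m_I^N=\max(1,(N^\beta/h_I)^{1/2})$. Since $m_I^N\ge1$, the product formula for Wick polynomials and the Cauchy–Schwarz inequality give
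$$[QQ']_N\lesssim[Q]_N[Q']_N\tag{3.3}$$
when the total degree is at most four.

If $g$ is a bump at $(K,y)$, then $\langle g,g_I\rangle$ vanishes unless $K/6\le K_I\le6K$, and it is $O((1+K|y-y_I|)^{-11})$. Therefore
$$m_I^N|\langle g,g_I\rangle|\lesssim m_N(K,y)(1+K|y-y_I|)^{-10},\qquad[\langle\omega,g\rangle]_N\lesssim m_N(K,y),\tag{3.4}$$
where
$$m_N(K,y)=(K/N)^\beta(1+K|y|)^{1/4}+(N/K)^{\beta/2}.$$

We need two further estimates, proved in the Appendix. By Proposition A.1, for $H\in\mathcal V_N$,
$$\|QH\|\lesssim\{Q\}_N\|H\|,\qquad\|QH\|+N^{-\beta}\|\mathcal N(QH)\|\lesssim[Q]_N\|H\|.\tag{3.5}$$
The constants do not depend on the degree of $H$. Next, consider the material derivative
$$D_N=L+u_{\le4N}\cdot\nabla .$$
By Proposition A.2, if $g$ is a bump at $(K,y)$ with $K\le N$, the $0$-field $D_N\langle\omega,g\rangle$ belongs to the second chaos and
$$[D_N\langle\omega,g\rangle]_N\lesssim K(1+K|y|)^2(N/K)^\beta.\tag{3.6}$$

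The main step replaces a flux by a much smaller one of higher frequency.

PROPOSITION 3.1. *For every $A\ge8$ there is a power of two $R\ge A^{1/\beta}$ with the following property. For all $q$ and all $M\ge|q|^2$, there are linear maps $V\mapsto\Psi$ and $V\mapsto V'$, defined on the vector valued $V\in\mathcal V_M$, such that:*

(a) *$V+\mathcal T\Psi\equiv V'$ as $q$-fields;*

(b) *$\Psi$ is a centered polynomial of band $RM$, and the degrees of $\Psi$ and $V'$ exceed that of $V$ by at most two;*

(c) *if $\Pi_1$ is the orthogonal projection on $\mathcal V_{RM}$ and $\Pi_m$, $m\ge2$, is that on $\mathcal V_{R^mM}\ominus\mathcal V_{R^{m-1}M}$, then*
$$\|\Pi_mV'\|\le A^{-m}\|V\|,\qquad\|\Pi_m\Psi\|\le A^{-m}M^{-1}\|V\|,\qquad m\ge1.$$

PROOF. Let $\ell$ be a large integer. Throughout the proof, $N$ runs over the $\ell$ values $8M,16M,\dots,2^{\ell+2}M$.

*Step* 1. Put $\Psi_N=\psi_NV^\perp$ and $b=u_{\le4N}$. We have
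$$-\psi_{\le4N}\nabla^\perp\operatorname{div}\Psi_N\equiv b\operatorname{div}\Psi_N\equiv b\cdot\nabla\Psi_N-\Psi_N\cdot\nabla b .$$
Indeed, the first two fields differ by $\nabla^\perp(\psi_{\le4N}\operatorname{div}\Psi_N)$, and the last two by the divergence of the antisymmetric tensor $b\otimes\Psi_N-\Psi_N\otimes b$. Consequently
$$\mathcal T\Psi_N\equiv D_N\Psi_N-\Psi_N\cdot\nabla b-\psi_{>4N}\nabla^\perp\operatorname{div}\Psi_N=Q_NV+E_N .$$
Here the matrix $Q_N$ collects the terms in which $V$ is not differentiated:
$$Q_Nv=(D_N\psi_N)v^\perp-\psi_N(v^\perp\cdot\nabla)b-\psi_{>4N}(v^\perp\cdot\nabla)\nabla^\perp\psi_N,$$
$$E_N=\psi_ND_NV^\perp-\psi_{>4N}\big[\nabla^\perp\operatorname{div}(\psi_NV^\perp)-(V^\perp\cdot\nabla)\nabla^\perp\psi_N\big].$$

The first term of $Q_N$ is centered. So is the third, because its factors have disjoint spectra. For the second, the symmetries of $\mathbb Z^2$ give
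$$\mathbb E_\mu[\psi_N\partial_i\partial_j\psi_{\le4N}]=-\sigma_N\delta_{ij},\qquad\sigma_N=\frac12\sum_{k\ne0}\frac{\chi_N(k)}{|k|^2},$$
and $\sigma_N$ is bounded above and below by positive constants. Since $(v^\perp)^\perp=-v$, we obtain $\mathbb E_\mu Q_N=-\sigma_N\,\mathrm{Id}$. Hence $\tilde Q_N=Q_N+\sigma_N\,\mathrm{Id}$ belongs to the second chaos.

With $\sigma=\sum_N\sigma_N\gtrsim\ell$, define
$$\Psi=\frac1\sigma\sum_N\Psi_N,\qquad V'=\frac1\sigma\sum_N(\tilde Q_NV+E_N).$$
Then (a) holds. Since $\psi_N$ is independent of $V$, the field $\Psi$ is centered. The rest of (b) is clear if $R\ge2^{\ell+4}$.

*Step* 2. We estimate the terms for a fixed $N$. By (3.4) and (3.6), for $j\le2$,
$$[\nabla^j\psi_N]_N\lesssim N^{j-1},\quad[\psi_{>4N}]_N\lesssim N^{-1},\quad[b]_N\lesssim N^{\beta/2},\quad[\nabla b]_N\lesssim N,\quad[D_N\psi_N]_N\lesssim1.\tag{3.7}$$
Thus $[\tilde Q_N]_N\lesssim1$ by (3.3).

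Let $H\in\mathcal V_M$. If $a_IH\ne0$, then $h_I\le M^\beta$, so that $K_I\le M$ and $\rho_I\le(M/K_I)^{1/10}$. There are $O((M/K)^{1/5})$ such indices with $K_I=K$, and for each of them $\|a_IH\|\le(M/K)^{\beta/2}\|H\|$. Since $\frac25+\frac32\beta<1$, it follows that, for $j=1,2$,
$$\sum_IK_I^j\rho_I^2(N/K_I)^\beta\|a_IH\|\lesssim M^j(N/M)^\beta\|H\|\le(MN)^{j/2}\|H\|.\tag{3.8}$$

For a finite sum $\sum_iQ_iH_i$ with $H_i\in\mathcal V_M$, call $\sum_i[Q_i]_N\|H_i\|$ its *cost*. The chain rule gives
$$\nabla V=iq\,V+\sum_I(\nabla\xi_I)\,a_IV,\qquad D_NV=i(q\cdot b)V+\sum_I(D_N\xi_I)\,a_IV,$$
where $\xi_I$ is regarded as a $0$-field. By (3.4), (3.6), (3.7), (3.8) and $|q|\le M^{1/2}$, both sums have cost $\lesssim(MN)^{1/2}\|V\|$. Differentiating the first formula again and using (3.3), we find that $\nabla^2V$ has cost $\lesssim MN\|V\|$. In these three sums the $Q_i$ have degree at most two.

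The terms of $E_N$ have the forms $\psi_ND_NV$, $\psi_{>4N}\nabla\psi_N\nabla V$ and $\psi_{>4N}\psi_N\nabla^2V$. By (3.3) and (3.7), $E_N$ has cost $\lesssim(M/N)^{1/2}\|V\|$. As $\mathcal V_M\subset\mathcal V_N$, (3.5) yields
$$\|F\|+N^{-\beta}\|\mathcal NF\|\lesssim\|V\|\qquad\text{for }F=\tilde Q_NV,\quad(N/M)^{1/2}E_N,\quad N\Psi_N.\tag{3.9}$$

*Step* 3. The terms $\tilde Q_N$ are almost orthogonal. For every $I$,
$$\sum_N(\bar m_I^M/m_I^N)^2\lesssim1 .$$
Indeed, if $h_I\ge M^\beta$, the ratio is at most $\min(N^\beta/h_I,(h_I/N^\beta)^{1/2})$. Otherwise it is at most $(M/N)^{\beta/2}$. We apply the Cauchy–Schwarz inequality in $N$ to each Wick coefficient and obtain
$$\Big\{\sum_N\tilde Q_N\Big\}_M^2\lesssim\sum_N[\tilde Q_N]_N^2\lesssim\ell .$$
By the first estimate in (3.5), and by (3.9),
$$\|V'\|\lesssim\ell^{-1/2}\|V\|,\qquad M\|\Psi\|\lesssim\ell^{-1}\|V\|.$$
We fix $\ell=\ell(A)$ so large that both quantities are at most $A^{-1}\|V\|$. This proves (c) for $m=1$.

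From (3.9) we also have $\|\mathcal NV'\|+M\|\mathcal N\Psi\|\le C_\ell M^\beta\|V\|$, with $C_\ell\ge1$. For $m\ge2$ this gives
$$\|\Pi_mV'\|+M\|\Pi_m\Psi\|\le C_\ell R^{-\beta(m-1)}\|V\|.$$
It remains to choose $R\ge2^{\ell+4}$ with $R^\beta\ge C_\ell A^2$. $\square$

We now iterate. We write $M_j=R^jM$ and denote by $\Pi_m^j$ the projections of Proposition 3.1 with $M_j$ in place of $M$.

PROPOSITION 3.2. *There is $\gamma\in(0,1)$ with the following property. Let $e\in\mathbb R^2$ be a unit vector and let $|q|^2\le M\le\Lambda$. Then there are a polynomial $\Psi$ of band $\Lambda$ and a vector $V\in L^2(\mu)$ such that $e+\mathcal T\Psi\equiv V$ as $q$-fields, and*
$$\|\Psi\|\lesssim M^{-1},\qquad\|S^{1/2}\Psi\|\lesssim1,\qquad\|V\|+\Lambda^{-1}\big(\|\nabla^2\Psi\|+\|S\Psi\|\big)\lesssim(M/\Lambda)^\gamma .$$

PROOF. Take $A=8$ and define $\gamma$ by $R^\gamma=4$. Let $V_0=e$. Given $V_j\in\mathcal V_{M_j}$, let $\Psi_j$ and $V_j'$ be provided by Proposition 3.1, and set
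$$V_n=\sum_{j<n}\Pi^j_{n-j}V_j'\in\mathcal V_{M_n},\qquad n\ge1.$$
Since $\|V_n\|\le\sum_{j<n}8^{j-n}\|V_j\|$, induction gives $\|V_n\|\le4^{-n}$. Hence $\|\Psi_j\|\le4^{-j}/M_j$.

Let $n$ be the largest integer with $M_n\le\Lambda$, so that $4^{-n}\le4(M/\Lambda)^\gamma$. If $n=0$, take $\Psi=0$ and $V=e$. Otherwise put $\Psi=\sum_{j<n}\Psi_j$. Adding the relations (a) for $j<n$, we get
$$e+\mathcal T\Psi\equiv V:=\sum_{j<n}\sum_{m\ge n-j}\Pi_m^jV_j',\qquad\|V\|\le2\cdot4^{-n}.$$
Finally, $\Psi_j$ has band $RM_j$. By (3.2), $\|S^{1/2}\Psi_j\|\lesssim4^{-j}$ and $\|\nabla^2\Psi_j\|+\|S\Psi_j\|\lesssim4^{-j}M_j$. Summation over $j<n$ completes the proof, since $R\ge8$. $\square$

**4. Turbulent diffusion and nonuniqueness.** Let $\omega$ be a white noise solution, let $0<\kappa\le1$, and put
$$\varepsilon=\max(\kappa,\nu),\qquad\eta=\gamma/160 .$$
Let $G=\nabla\theta$, where $\theta$ is either a periodic solution of (2.2) or the solution $x_1+\vartheta$. For a smooth vector field $\Phi$, (2.2) with $f=-\operatorname{div}\Phi$ reads
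$$\frac d{dt}\langle G,\Phi\rangle=\langle G,\ -\psi\nabla^\perp\operatorname{div}\Phi+\kappa\nabla\operatorname{div}\Phi\rangle.\tag{4.1}$$

Take $\Psi$ and $V$ from Proposition 3.2, with $\Lambda\le1/\varepsilon$, and set
$$Y=V+\kappa\nabla\operatorname{div}\Psi-\nu S\Psi,\qquad\text{so that}\qquad\|Y\|\lesssim(M/\Lambda)^\gamma.\tag{4.2}$$
Write $\Psi_t=\Psi(\cdot,\omega_t)$ and $Y_t=Y(\cdot,\omega_t)$. The field $\Psi_t$ is a trigonometric polynomial, and (2.1) applies to each of its coefficients. Let $Z_t$ be its martingale part. Equivalent fields have the same pairing with $G$. Therefore (4.1), (2.1) and (3.1) give
$$d\langle G,\Psi_t\rangle=\langle G,\ Y_t-e\,e^{iq\cdot x}\rangle\,dt+\langle G,dZ_t\rangle.\tag{4.3}$$

For an interval $\mathcal I$ of length $\tau$, we let $\zeta_{\mathcal I}\ge0$ be a smooth function supported in $\mathcal I$, with integral one, $\zeta_{\mathcal I}\lesssim\tau^{-1}$ and $|\zeta_{\mathcal I}'|\lesssim\tau^{-2}$.

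THEOREM 4.1. *There is an absolute constant $c>0$ such that, for all $\nu\in[0,1]$, $\kappa\in(0,1]$ and every white noise solution,*
$$\kappa_{\rm eff}(t)\ge c\,\kappa\Big(\frac{\min(t,1)}{\max(\kappa,\nu)}\Big)^\eta\qquad\text{for all }t>0 .$$

PROOF. Let $t'=\min(t,1)$ and $G=e_1+\nabla\vartheta$. Since $\langle G,e_1\rangle=1$, we have $\kappa_{\rm eff}\ge\kappa$, so we may assume $t'\ge4\varepsilon$. Choose $q=0$, $e=e_1$, $\Lambda=1/\varepsilon$, and $M$ between $(t'\varepsilon)^{-1/2}$ and $2(t'\varepsilon)^{-1/2}$. Then $M\le\Lambda$.

We integrate (4.3) against $\zeta=\zeta_{[0,t]}$. The stochastic integral involves finitely many Fourier coefficients of $G$. These are adapted and have all moments by (2.4), so the integral is centered. Hence
$$1=\mathbb E\int_0^t\big(\zeta\langle G,Y_s\rangle+\zeta'\langle G,\Psi_s\rangle\big)\,ds\lesssim\big(\|Y\|+t^{-1}\|\Psi\|\big)\Big(\frac{\kappa_{\rm eff}(t)}\kappa\Big)^{1/2},$$
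where we used that $\omega_s$ has law $\mu$. By (4.2) and Proposition 3.2,
$$\|Y\|+t^{-1}\|\Psi\|\lesssim(\varepsilon/t')^{\gamma/2}+(\varepsilon/t')^{1/2}.$$
This proves the bound with exponent $\gamma\ge\eta$. $\square$

For the decay estimate we argue path by path, so that the exceptional set does not depend on the initial datum.

THEOREM 4.2. *There is an absolute constant $C$ such that, for all $\nu\in[0,1]$, $\kappa\in(0,1]$, $t\ge1$ and every white noise solution,*
$$\mathbb P\Big(\|U(t)\|_{L^2\to L^2}\le\exp(-\kappa\varepsilon^{-\eta}t)\Big)\ge1-C\varepsilon^\eta,\qquad\varepsilon=\max(\kappa,\nu).$$

PROOF. We may assume that $\varepsilon$ is small. Set
$$\Lambda=\varepsilon^{-1/5},\qquad\delta=\varepsilon^{\gamma/20},\qquad\lambda=\delta^{-1/4}=\varepsilon^{-2\eta},$$
and let $M$ be the largest power of two not exceeding $\Lambda^{1/2}$. Then $\lambda^2\le M$. Divide $[0,t]$ into intervals of a common length $\tau\in[\delta/2,\delta]$. With these choices,
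$$(M/\Lambda)^\gamma+(M\tau)^{-1}+\Lambda^2\sqrt\nu\lesssim\delta,\qquad\tau^{-1}\lesssim\Lambda^2.\tag{4.4}$$

*Step* 1. Let $\mathcal I=[s,s+\tau]$ be one of the intervals, and write $|f|_{\mathcal I}^2=\tau^{-1}\int_{\mathcal I}f^2$. For a solution $\theta$ of mean zero, put $\Gamma=\big|\,\|\nabla\theta\|_2\big|_{\mathcal I}$.

Fix $0<|q|\le\lambda$, take $e=q/|q|$, and normalize the martingale by $Z_s=0$. The coefficients of $\Psi_r-Z_r$ are absolutely continuous in $r$. The computation leading to (4.3) thus gives, almost surely and for all $\theta$ at once,
$$\frac d{dr}\langle G,\Psi_r-Z_r\rangle=\langle G,\ Y_r-e\,e^{iq\cdot x}+\psi\nabla^\perp\operatorname{div}Z_r-\kappa\nabla\operatorname{div}Z_r\rangle .$$
Here $\langle G,e\,e^{iq\cdot x}\rangle=-i|q|\langle\theta,e^{iq\cdot x}\rangle$, and $Z_r$ has spectrum in $|k|\le2\Lambda$. Integration against $\zeta_{\mathcal I}$ yields
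$$\Big|\int\zeta_{\mathcal I}\langle\theta,e^{iq\cdot x}\rangle\,dr\Big|\lesssim\Gamma\,\Big|\,\|Y_r\|_2+\tau^{-1}\|\Psi_r\|_2+\Lambda^2(1+\|\psi\|_\infty)\|Z_r\|_2\Big|_{\mathcal I}.$$
By (2.1), Proposition 3.2 and Doob's inequality, $\mathbb E\sup_{\mathcal I}\|Z_r\|_2^2\lesssim\nu$. By (4.2), (4.4) and the Cauchy–Schwarz inequality, the factor multiplying $\Gamma$ has expectation $\lesssim\delta$.

By (2.2), the oscillation of $\langle\theta,e^{iq\cdot x}\rangle$ on $\mathcal I$ is at most $|q|\tau\Gamma\,\big|1+\|\psi\|_\infty\big|_{\mathcal I}$. Hence there is a random variable $X_q$, the same for all $\theta$, such that
$$\sup_{\mathcal I}|\langle\theta,e^{iq\cdot x}\rangle|\le X_q\Gamma,\qquad\mathbb EX_q\lesssim|q|\delta .$$

*Step* 2. Put $X_{\mathcal I}=\lambda^{-1}+\sum_{0<|q|\le\lambda}X_q$. Then $\mathbb EX_{\mathcal I}\lesssim\lambda^{-1}+\lambda^3\delta\lesssim\lambda^{-1}$. The modes $|q|>\lambda$ contribute at most $\lambda^{-2}\|\nabla\theta\|_2^2$ to $\|\theta\|_2^2$. As $\|\theta\|_2$ is nonincreasing,
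$$\|\theta(s+\tau)\|_2\le\big|\,\|\theta\|_2\big|_{\mathcal I}\le X_{\mathcal I}\Gamma .$$
Inserting this into (2.3), we obtain
$$\|\theta(s)\|_2^2\ge(1+2\kappa\tau X_{\mathcal I}^{-2})\|\theta(s+\tau)\|_2^2\ge\exp(\kappa\tau X_{\mathcal I}^{-2})\|\theta(s+\tau)\|_2^2 .$$
The last inequality holds because $2\kappa\tau X_{\mathcal I}^{-2}\le2\delta\lambda^2\le1$.

*Step* 3. Let $\bar X$ be the average of the $X_{\mathcal I}$ over all the intervals. Multiplying the last inequalities and using the convexity of $x^{-2}$, we get
$$\|U(t)\|_{L^2\to L^2}\le\exp(-\kappa t/2\bar X^2).$$
By Markov's inequality, $\bar X\le\frac12\lambda^{-1/2}$ outside an event of probability $\lesssim\lambda^{-1/2}=\varepsilon^\eta$. In that case $1/(2\bar X^2)\ge\varepsilon^{-\eta}$. $\square$

REMARK 4.1. If the solution is stationary and ergodic, Kingman's theorem shows that $t^{-1}\log\|U(t)\|_{L^2\to L^2}$ converges almost surely to a constant. By Theorem 4.2, this constant is at most $-\kappa\varepsilon^{-\eta}$ once $C\varepsilon^\eta<1$.

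We turn to the case $\nu=\kappa=0$. A density $r(t,x,\omega)$ for the pair formed by a marked particle and the vorticity, taken with respect to $dx\otimes\mu$, obeys the Liouville equation
$$\partial_tr+Lr+u\cdot\nabla_xr=0.\tag{4.5}$$
If $r$ is bounded in time with values in $L^2(\mu;H^s)$, $s>0$, we say that it solves (4.5) with zero initial datum when
$$\int_0^\infty\mathbb E_\mu\big[\langle r,(\partial_t+L)\Phi\rangle+\langle u,r\nabla\Phi\rangle\big]\,dt=0$$
for all $\Phi=\varphi(t,x)H(\omega)$. Here $\varphi\in C_c^\infty([0,\infty)\times\mathbb T^2)$, and $H$ is a $C^1_b$ function of finitely many Fourier coefficients. Likewise, $\theta\in L^2_{\rm loc}([0,\infty);H^s)$ solves the transport equation with zero initial datum when $\int_0^\infty[\langle\theta,\partial_t\varphi\rangle+\langle u,\theta\nabla\varphi\rangle]\,dt=0$ for all such $\varphi$.

Let $\zeta\ne0$ be real, with compact support in $(0,\infty)$, and such that $|\zeta^{(k)}|\le\alpha^{k+1}(k!)^2$ for some $\alpha$ and all $k$. Such Gevrey functions exist with support in any given interval.

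THEOREM 4.3. *Let $2\le p<\infty$ and $q\ne0$. There are $s>0$ and a real function $r$, bounded in time with values in $L^p(dx\otimes\mu)\cap L^2(\mu;H^s)$, such that:*

(a) *$r(t)=0$ for $t\notin\operatorname{supp}\zeta$, and $\mathbb E_\mu r(t,x,\cdot)=\zeta(t)\cos(q\cdot x)$;*

(b) *$r$ solves* (4.5) *with zero initial datum;*

(c) *for every white noise solution of the Euler equation, $\theta(t,x)=r(t,x,\omega_t)$ almost surely solves $\partial_t\theta+u\cdot\nabla\theta=0$ with zero initial datum.*

*In particular, uniqueness fails for both equations.*

PROOF. Constants may now depend on $p$, $q$ and $\alpha$. We apply Proposition 3.1 with $A=8p$ and fix $M\ge\max(|q|^2,6\alpha)$.

*Step* 1. The $q$-field $F(t)=-i\big(\zeta'(t)q/|q|^2+\zeta(t)\psi q^\perp\big)$ satisfies
$$\operatorname{div}F=(\partial_t+u\cdot\nabla)(\zeta e^{iq\cdot x}).$$
Let $F_0$ be its projection on $\mathcal V_{M_0}$, and $F_n$ its projection on $\mathcal V_{M_n}\ominus\mathcal V_{M_{n-1}}$. For functions of time, define
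$$|V|_n=\sup_{t,k}\frac{\|\partial_t^kV(t)\|}{\alpha_n^k(k!)^2},\qquad\alpha_n=2^{n+1}\alpha .$$
Since $(k+1)^2\le3\cdot2^k$, we have
$$|\partial_tV|_n\le3\alpha_j|V|_j\le M_j|V|_j\qquad\text{for }j<n.\tag{4.6}$$
Moreover $\|\mathcal N\psi\|\le[\psi]_1<\infty$ by (3.4), and $R^\beta\ge A$. Hence $|F_n|_n\le C_0A^{-n}$.

Define recursively
$$V_n=F_n+\sum_{j<n}\Pi^j_{n-j}(V_j'+\partial_t\Psi_j),$$
where $\Psi_j(t)$ and $V_j'(t)$ are associated with $V_j(t)\in\mathcal V_{M_j}$ by Proposition 3.1. These linear maps commute with $\partial_t$. Part (c) of that proposition and (4.6) give
$$|V_n|_n\le C_0A^{-n}+2\sum_{j<n}A^{j-n}|V_j|_j .$$
By induction, $|V_n|_n\le3C_0(2p)^{-n}$. Adding the relations (a) of Proposition 3.1, we find
$$F+(\partial_t+\mathcal T)\sum_{j<n}\Psi_j\equiv Y_n:=\sum_{j\ge n}F_j+\sum_{j<n}\sum_{m\ge n-j}\Pi_m^j(V_j'+\partial_t\Psi_j),$$
with $\sup_t\|Y_n\|\lesssim(2p)^{-n}$. By (3.1), the field $r_n=\zeta e^{iq\cdot x}+\sum_{j<n}\operatorname{div}\Psi_j$ satisfies
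$$\partial_tr_n+Lr_n+u\cdot\nabla r_n=\operatorname{div}Y_n.\tag{4.7}$$

*Step* 2. By (3.2), $\|\operatorname{div}\Psi_j\|\lesssim(2p)^{-j}$ uniformly in time. The degree of $V_j$ is at most $2j+1$, so that of $\Psi_j$ is at most $2j+3$. On random variables of degree $d$, the $L^p$ norm is at most $(p-1)^{d/2}$ times the $L^2$ norm [15]. Therefore
$$\|\operatorname{div}\Psi_j\|_{L^p(dx\otimes\mu)}\lesssim2^{-j}.$$
The spectrum of $\Psi_j$ lies in $|k|\le2M_{j+1}$. If $R^s=2$, the same bound holds in $L^2(\mu;H^s)$. Thus $r_n$ converges in both spaces, uniformly in time. Let $r$ be the real part of the limit. Each $\Psi_j$ is centered and vanishes for $t\notin\operatorname{supp}\zeta$, which proves (a).

*Step* 3. We test (4.7) against $\Phi$ and use the antisymmetry of $L$. Since $L\Phi$ is square integrable and $u\in L^2(\mu;H^{-s})$, we may let $n\to\infty$. This proves (b).

Along a white noise solution with $\nu=0$, (2.1) and (4.7) show that $\theta_n(t,x)=r_n(t,x,\omega_t)$ satisfies
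$$\partial_t\theta_n+u\cdot\nabla\theta_n=\operatorname{div}Y_n(t,\cdot,\omega_t).$$
As $\omega_t$ has law $\mu$, every term of the weak formulation converges in $L^1(\mathbb P)$, and the right-hand side tends to zero. Taking a countable dense set of test functions, we obtain (c). $\square$

REMARK 4.2. The theorem concerns signed solutions. It does not assert that $r$ is bounded or that $1+r$ is nonnegative.

## APPENDIX

We prove here the estimates (3.5) and (3.6).

PROPOSITION A.1. *If $H\in\mathcal V_N$ and $Q$ has degree at most four, then*
$$\|QH\|\lesssim\{Q\}_N\|H\|,\qquad\|QH\|+N^{-\beta}\|\mathcal N(QH)\|\lesssim[Q]_N\|H\|.$$

PROOF. By approximation, we may assume that $Q$ has finitely many coefficients. Multiplication by $Q$ is a sum of a bounded number of operators
$$T=\sum c_{\mathbf I,\mathbf I'}\,a^*_{\mathbf I}a_{\mathbf I'},$$
where $\mathbf I$ and $\mathbf I'$ are tuples of indices of fixed lengths, with total length at most four.

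Put $\pi_I=\min(1,h_I/N^\beta)=(\bar m_I^N)^{-2}$, let $\pi_{\mathbf I}$ be the product over a tuple, and let $\mathcal M=\sum\pi_Ia_I^*a_I$. The vector $H$ lies in the spectral subspace $\{\mathcal M\le1\}$. Since $\pi_I\le1$, the vector $H'=TH$ lies in $\{\mathcal M\le5\}$. Both subspaces are stable under the $a_I$, so
$$\sum\pi_{\mathbf I'}\|a_{\mathbf I'}H\|^2\le\|H\|^2,\qquad\sum\pi_{\mathbf I}\|a_{\mathbf I}H'\|^2\le5^4\|H'\|^2 .$$
By the Cauchy–Schwarz inequality,
$$\|H'\|^2\le\sum|c_{\mathbf I,\mathbf I'}|\,\|a_{\mathbf I}H'\|\,\|a_{\mathbf I'}H\|\le25\Big(\sum\frac{|c_{\mathbf I,\mathbf I'}|^2}{\pi_{\mathbf I}\pi_{\mathbf I'}}\Big)^{1/2}\|H'\|\,\|H\|.\tag{A.1}$$
This proves the first estimate.

For the second, write $\mathcal NTH=T\mathcal NH+(\mathcal NT-T\mathcal N)H$. The vector $N^{-\beta}\mathcal NH$ belongs to $\mathcal V_N$ and has norm at most $\|H\|$. The commutator has the same form as $T$, with the coefficients multiplied by $\sum_{I\in\mathbf I}h_I-\sum_{I\in\mathbf I'}h_I$. We apply (A.1) to both terms and use $(1+h_I/N^\beta)\bar m_I^N\le2m_I^N$. $\square$

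The second estimate contains all that we use about the form of the Euler nonlinearity. Large scales act on an eddy only through velocity differences, and small scales act on it only through a stress.

PROPOSITION A.2. *Let $g$ be a bump at $(K,y)$, let $K\le N$ and $\rho=1+K|y|$. Then $D_N\langle\omega,g\rangle$ belongs to the second chaos and*
$$[D_N\langle\omega,g\rangle]_N\lesssim K\rho^2(N/K)^\beta .$$

PROOF. We have
$$D_N\langle\omega,g\rangle=B_g-u_{\le4N}(0)\cdot\langle\omega,\nabla g\rangle .$$
Both terms are quadratic. The first is centered. So is the second, being the divergence of a stationary field.

Let $v=u_{\le K/32}$, with $v=0$ if $K<32$, and let $w=u-v=\sum_{J\ge K/16}u_J$. Put $\tilde u=\sum_{K/4\le J\le4K}u_J$ and $\tilde\omega=\nabla^\perp\cdot\tilde u$. We expand $B_g$ in $v$ and $w$, first with a frequency cutoff on $\omega$, which the bounds below allow us to remove.

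The spectrum of $v$ lies in $|k|\le K/16$. Hence the term quadratic in $v$ vanishes, and in the mixed terms $w$ may be replaced by $\tilde u$. In the term quadratic in $w$ we use $w\cdot\nabla(\nabla^\perp\cdot w)=\nabla^\perp\cdot\operatorname{div}(w\otimes w)$. We obtain $D_N\langle\omega,g\rangle=T_1+T_2+T_3$, where
$$T_1=\int\big[\tilde\omega(x)(v(x)-v(0))+(\nabla^\perp\cdot v)(x)\,\tilde u(x)\big]\cdot\nabla g(x)\,dx,$$
$$T_2=-\sum_{K/16\le J\le4N}u_J(0)\cdot\langle\omega,\nabla g\rangle,\qquad T_3=-\sum_{J,J'\ge K/16}\int u_J\otimes u_{J'}:\nabla\nabla^\perp g\,dx .$$

Write $d(x)=1+K|x|$ and $m=(N/K)^{\beta/2}$. By (3.4),
$$[\tilde\omega(x)]_N+K[\tilde u(x)]_N+[\nabla v(x)]_N\lesssim Km\,d(x)^{1/4}.$$
Integration along a shortest segment from $0$ to $x$ gives $[v(x)-v(0)]_N\lesssim m\,d(x)^{5/4}$. By (3.3),
$$[T_1]_N\lesssim Km^2\int d^{3/2}|\nabla g|\,dx\lesssim Km^2\rho^{3/2}.$$
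Next, $[u_J(0)]_N\lesssim(N/J)^{\beta/2}$ for $J\le4N$, so that $[T_2]_N\lesssim Km^2\rho^{1/4}$.

In $T_3$ only comparable $J$ and $J'$ contribute, because the spectrum of $g$ lies in $|k|\le2K$. Each term is a sum of four expressions
$$T_{J,J'}=\int f(x)\langle\omega,g_x\rangle\langle\omega,g_x'\rangle\,dx,$$
where $\pm f$ is a second derivative of $g$, and $g_x$, $g_x'$ are bumps at $(J,x)$, $(J',x)$. This variable is centered, since $\int f=0$ and the expectation of the product does not depend on $x$. Its kernel is the symmetrization of $\int f(x)\,g_x\otimes g_x'\,dx$.

By (3.4),
$$\sum_I(m_I^N)^2|\langle g_x,g_I\rangle\langle g_z,g_I\rangle|\lesssim m_N(J,x)\,m_N(J,z)\,(1+J|x-z|)^{-3},$$
and the same holds for $g'$. Expanding the square of the norm and using Young's inequality, we find
$$[T_{J,J'}]_N^2\lesssim\iint\frac{|f(x)|\,m_N(J,x)^2\,|f(z)|\,m_N(J,z)^2}{(1+J|x-z|)^6}\,dx\,dz\lesssim J^{-2}\int|f|^2m_N(J,x)^4\,dx .$$
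For $J\ge K/16$ we have $m_N(J,x)\lesssim m\,(J/K)^{\beta+1/4}d(x)^{1/4}$. Moreover $\int|f|^2d\,dx\lesssim K^4\rho$. Thus
$$[T_{J,J'}]_N\lesssim Km^2\rho^{1/2}(K/J)^{1/2-2\beta}.$$
This is summable in $J$, and so $[T_3]_N\lesssim Km^2\rho^{1/2}$. The three bounds together give the claim. $\square$

## REFERENCES

[1] ALBEVERIO, S. and CRUZEIRO, A. B. (1990). Global flows with invariant (Gibbs) measures for Euler and Navier–Stokes two dimensional fluids. *Comm. Math. Phys.* **129** 431–444.

[2] ALBEVERIO, S. and FERRARIO, B. (2004). Uniqueness of solutions of the stochastic Navier–Stokes equation with invariant measure given by the enstrophy. *Ann. Probab.* **32** 1632–1649.

[3] ALBEVERIO, S., RIBEIRO DE FARIA, M. and HØEGH-KROHN, R. (1979). Stationary measures for the periodic Euler flow in two dimensions. *J. Statist. Phys.* **20** 585–595.

[4] ARMSTRONG, S., BOU-RABEE, A. and KUUSI, T. (2026). Superdiffusion and anomalous regularization in self-similar random incompressible flows. arXiv:2601.22142.

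[5] ARMSTRONG, S. and VICOL, V. (2025). Anomalous diffusion by fractal homogenization. *Ann. PDE* **11**.

[6] BAGNARA, M., BOUTROS, D. W., DE LELLIS, C. and MAYBORODA, S. (2026). Regularity thresholds for anomalous dissipation and related phenomena in passive scalars. arXiv:2603.11466.

[7] BEDROSSIAN, J., BLUMENTHAL, A. and PUNSHON-SMITH, S. (2021). Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection–diffusion by stochastic Navier–Stokes. *Probab. Theory Related Fields* **179** 777–834.

[8] BURCZAK, J., SZÉKELYHIDI, L. and WU, B. (2023). Anomalous dissipation and Euler flows. arXiv:2310.02934.

[9] DA PRATO, G. and DEBUSSCHE, A. (2002). Two-dimensional Navier–Stokes equations driven by a space-time white noise. *J. Funct. Anal.* **196** 180–210.

[10] FANNJIANG, A. and PAPANICOLAOU, G. (1994). Convection enhanced diffusion for periodic flows. *SIAM J. Appl. Math.* **54** 333–408.

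[11] FEFFERMAN, C. and MAYBORODA, S. (2026). Richardson dispersion, anomalous dissipation, and an Obukhov–Corrsin–Yaglom law for a kinematic model of turbulence. arXiv:2611.07694.

[12] FLANDOLI, F. (2018). Weak vorticity formulation of 2D Euler equations with white noise initial condition. *Comm. Partial Differential Equations* **43** 1102–1149.

[13] HAIRER, M. and ROSATI, T. (2024). Global existence for perturbations of the 2D stochastic Navier–Stokes equations with space-time white noise. *Ann. PDE* **10**.

[14] HOFMANOVÁ, M., PAPPALETTERA, U., ZHU, R. and ZHU, X. (2023). Anomalous and total dissipation due to advection by solutions of randomly forced Navier–Stokes equations. arXiv:2305.08090.

[15] JANSON, S. (1997). *Gaussian Hilbert Spaces.* Cambridge Univ. Press.

[16] JIMENEZ, R., MAYBORODA, S., DE LELLIS, C., SPERGEL, D. N. and ENGELSTEIN, M. (2026). Eddies that ride the flow: a model of turbulence with Richardson dispersion and anomalous dissipation. arXiv:2611.07121.

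[17] LANDIM, C., QUASTEL, J., SALMHOFER, M. and YAU, H.-T. (2004). Superdiffusivity of asymmetric exclusion process in dimensions one and two. *Comm. Math. Phys.* **244** 455–481.

[18] LIONS, J.-L. and MAGENES, E. (1972). *Non-Homogeneous Boundary Value Problems and Applications* **I**. Springer, Berlin.

[19] MEYER, Y. (1992). *Wavelets and Operators.* Cambridge Univ. Press.

[20] MODENA, S. and SZÉKELYHIDI, L. (2018). Non-uniqueness for the transport equation with Sobolev vector fields. *Ann. PDE* **4**.

[21] TÓTH, B. and VALKÓ, B. (2012). Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. *J. Stat. Phys.* **147** 113–131.
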